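\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\mup}{\mu_{p^\infty}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
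\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Toric periods and central zeros for newforms of prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime $p\geq 5$. We prove a Manin--Mumford type theorem for the weight two newforms on $\Gamma_0(p^n)$, $n\geq 1$, of analytic rank at least two. Apart from finitely many, they come in finitely many families whose Hecke traces are exponential polynomials, and such a family specializes to newforms of analytic rank at least two at \emph{every} root of unity of $p$-power order. Hence their number up to level $p^n$ is either bounded or of exact order $p^{n/2}$. The proof combines $p$-adic toric periods with a transcendence argument.
\end{abstract}

\maketitle

\section{Introduction}

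Fix a prime $p\geq 5$, and let $\cF$ be the set of cuspidal newforms of weight $2$, trivial character and level a power of $p$. The formulae of Waldspurger and Gross--Zagier express central $L$-values and derivatives of $f\in\cF$ through a global toric period and local integrals. Hu, Shu and Yin \cite{HSY} evaluate such local integrals for supercuspidal newforms of large conductor, with the Birch and Swinnerton-Dyer (BSD) conjecture in view. Here we ask for which $f$ the global periods all vanish.

Call $f$ \emph{exceptional} if
\begin{equation}
\ord_{s=1}L(f,s)\geq 2.
\end{equation}
Let $\Sigma\subset\cF$ be the set of exceptional forms, and let $N(n)$ be the number of those of level at most $p^n$. The set $\Sigma$ can be non-empty, for instance when $p=389$. For $f\notin\Sigma$, the abelian variety $A_f$ satisfies the rank part of the BSD conjecture and has finite Tate--Shafarevich group, by \cite{GZ,KoL}.

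\subsection{A short history of non-vanishing in towers}
When the form is fixed and a character of $p$-power conductor varies, minimal vanishing is the subject of the theorems of Rohrlich \cite{Ro1,Ro2}, Vatsal \cite{Va} and Cornut \cite{Co}. Greenberg \cite{Gr} conjectured an analogue for Hida families. He also asked about minimal analytic rank when the newform varies and only the set of ramified primes is fixed; see the introduction of \cite{CN}. In our tower the expectation is that $\Sigma$ is finite.

There are $\asymp p^n$ forms of level at most $p^n$. Mollified moments show that a positive proportion of them have non-zero central value, see \cite{BF}. Such methods give no information on the shape of $\Sigma$.

\subsection{Main results}
An \emph{exponential polynomial} is a finite sum $\sum c_et^e$ with exponents $e\in\Z_p$. It can be evaluated at any $\xi\in\mup$.

\begin{defn}\label{Defn:family}
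A \emph{cyclotomic family} of degree $d$ is a sequence of exponential polynomials $A_n(t)$, $p\nmid n$, not all constant and with coefficients in one ring $\Z[\mu_{p^a}]$, with the following property. For every $\xi\in\mup$ there are $f_{\xi,1},\dots,f_{\xi,d}\in\cF$ such that
$$A_n(\xi)=a_n(f_{\xi,1})+\dots+a_n(f_{\xi,d})\qquad\text{for all $n$ prime to $p$.}$$
We identify the family with the set of all the forms $f_{\xi,i}$.
\end{defn}

Theta series give an example, see Section \ref{Sec:example}.

\begin{thm}\label{Thm:main}
The set $\Sigma$ is the union of a finite set and of finitely many (possibly no) cyclotomic families. Exactly one of the following holds:
\begin{enumerate}
\item $\Sigma$ is finite;
\item $p^{n/2}\ll N(n)\ll p^{n/2}$ for all large $n$.
\end{enumerate}
\end{thm}

The point is that whole families lie in $\Sigma$. An infinite set of exceptional forms, however sparse, forces exceptional forms at all scales. Thus any gain over $p^{n/2}$, along any subsequence, improves itself to finiteness.

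\begin{coro}\label{Cor:main}
Suppose that $\liminf p^{-n/2}N(n)=0$. This holds, for example, if there are arbitrarily long runs of consecutive $n$ with no exceptional newform of level $p^n$. Then all but finitely many of the $A_f$, $f\in\cF$, satisfy the rank part of the BSD conjecture and have finite Tate--Shafarevich group.
\end{coro}

The proof has three steps. In Section \ref{Sec:periods} we use toric periods to show that $\Sigma$ is cut out in $\cF$ by an ideal of the $p$-adic Hecke algebra, and that $N(n)\ll p^{n/2}$. As $\Sigma$ is Galois stable, its Hecke fields then have bounded degree over $\Q(\mup)$. In Section \ref{Sec:classical} we show that a $p$-adic eigensystem with algebraic integer eigenvalues in a number field, satisfying the Ramanujan bound, is classical. In Section \ref{Sec:families} we interpolate an infinite set of exceptional forms by exponential polynomials, and apply the first two steps at the remaining roots of unity.

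\begin{remark}
\begin{enumerate}
\item We expect that case (2) of Theorem \ref{Thm:main} never occurs, but we do not prove this. Greenberg's question for this tower is reduced to the non-existence of cyclotomic families inside $\Sigma$. It is not settled.
\item The passage from small Hecke fields to rigidity of formal tori goes back to Hida \cite{Hi} for ordinary families; see also Serban \cite{Sb} and Stubley \cite{St}. Both the coordinate $t$ and the classicality of the specializations are given in advance there. For forms of infinite slope both have to be produced.
\item Formula \eqref{Eq:log} is of the type found by Bertolini--Darmon--Prasanna \cite{BDP}; see \cite{LZZ,KrL} for levels divisible by $p$. Section \ref{Sec:classical} is modelled on Serre's treatment of rational abelian representations \cite[Chapter III]{Se3} and on Gelfond's use of resultants.
\end{enumerate}
\end{remark}

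\section{Notations and preliminary results}

\subsection{Notations and basics}
Fix embeddings of $\overline{\Q}$ into $\C$ and $\Qpb$. The letter $\ell$ denotes a prime different from $p$, and $\cO$ denotes the ring of integers of a finite extension of $\Q_p$. Put $\theta=q\,d/dq$.

For $f\in\cF$ let $\Q(f)$ be its Hecke field and $\pi_f$ its local component at $p$. The set $\Sigma$ is stable under Galois conjugation, by \cite[Chapter V, Corollary 1.3]{GZ}. The traces of wild inertia at $p$ lie in $\Q(f)$, which gives the following.

\begin{lem}[{\cite[Theorem 5.5]{Br}}]\label{Lem:Brumer}
If $f\in\cF$ has level $p^c$, then $\Q(f)$ contains the maximal real subfield of $\Q(\mu_{p^s})$ for some $s\geq c/2-2$.
\end{lem}

\subsection{Modular symbols and the Hecke algebra}
Let $G=\PGL_2(\Z_p)$, with principal congruence subgroups $G_n$, and let $\Gamma=\PGL_2(\Z)$. Let $\mathcal D$ be the group of degree zero divisors on $\mathbb P^1(\Q)$. Put
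$$\Pi=\Hom_\Gamma(\mathcal D,C(G)),$$
where $C(G)$ is the space of continuous $\Q_p$-valued functions, with $\Gamma$ acting by left and $G$ by right translation. Evaluation at the generator $\{0,\infty\}$ of $\mathcal D$ identifies $\Pi$ with a closed subrepresentation of $C(G)$.

The space $\Pi^{G_n}$ is the plus part of $H^1_c$ of the modular curve of level $G_n$. As $p\geq5$, the module $\mathcal D\otimes_\Gamma\Z_p[G/G_n]$ is torsion free, so $\Pi^{\rm sm}=\bigcup\Pi^{G_n}$ is dense. Hence $\Pi$ is the plus part of completed cohomology with compact support \cite{Em}. It carries commuting actions of $\PGL_2(\Q_p)$ and of $\cH=\Z[T_\ell:\ell\neq p]$. The weight two operators $T_n$, $p\nmid n$, form a basis of $\cH$. The action of $\cH$ on $\Pi^{\rm sm}$ is semisimple, and
\begin{equation}\label{Eq:smooth}
\Pi^{\rm sm}\otimes\Qpb=\mathrm{Eis}\oplus\bigoplus_{f\in\cF}\pi_f,\qquad \dim \mathrm{Eis}^{G_n}\ll p^{2n}.
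\end{equation}

Let $\T$ be the inverse limit of the images of $\cH\otimes\Z_p$ in $\End(\Pi^{G_n})$, and let $\T^0$ be its quotient acting faithfully on the cusp forms. The ring $\T$ acts on $\Pi$. It carries a pseudocharacter $\tau$ of the Galois group of $\Q$, unramified outside $p$, with cyclotomic determinant and $\tau(\mathrm{Frob}_\ell)=T_\ell$. It is a finite product of complete Noetherian local rings, these being quotients of pseudodeformation rings \cite{Ch}. In particular finitely many $T_\ell$ generate it topologically.

A \emph{point} of $\T$ is a continuous homomorphism $\lambda:\T\to\Qpb$. It has a semisimple Galois representation $\rho_\lambda$. We write $\lambda_f$ for the point given by $f$. Let $J\subset\T$ be generated by all $\tau(xyz)-\tau(xzy)$. Then $\lambda(J)=0$ if and only if $\rho_\lambda$ is reducible.

We shall use the estimate of Harris \cite{Ha}: for a finitely generated torsion $\Z_p[[G_1]]$-module $M$,
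\begin{equation}\label{Eq:Harris}
\dim M_{G_n}\otimes\Q_p\ll p^{2n}.
\end{equation}

\subsection{$p$-adic modular forms}\label{Sec:padic}
We use level one $p$-adic modular forms in the sense of Serre, with scalars extended to $\cO$. Let $X^{\rm ord}$ be the union of the non-supersingular residue discs of the $j$-line. We need the following facts \cite{Se1,Se2,Ka}.
\begin{enumerate}
\item[(a)] A form of even weight $k$ on $\Gamma_0(p^n)$ is a $p$-adic modular form of weight $k$. This also holds for the prime $2$.
\item[(b)] If $\sum b_nq^n$ has weight $2$, then $\sum_{p\nmid n}b_nq^n/n$ has weight $0$. A form of weight $0$ with integral coefficients is an analytic function on $X^{\rm ord}$ bounded by $1$.
\item[(c)] Non-zero $p$-adic modular forms of distinct weights are linearly independent. Indeed they are eigenvectors, for distinct characters, of Katz's action of $\Z_p^\times$.
\end{enumerate}

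\subsection{Quoted theorems}
\begin{thm}[Pan, {\cite[Section 6.3]{Pan}}]\label{Thm:Pan}
If $\lambda$ is a point of $\T^0$ with $\rho_\lambda$ irreducible, then the $\lambda$-eigenspace in the completed cohomology $\widetilde H^1$ of the modular curves $Y(p^n)$ is non-zero.
\end{thm}

\begin{thm}[Nesterenko, {\cite[Theorem 3]{Ne}}]\label{Thm:Nest}
If $\Psi\neq0$ is a complex polynomial of degree at most $\delta$, with $\delta\geq1$, then $\ord_q\Psi(E_2,E_4,E_6)\ll\delta^3$.
\end{thm}

\begin{thm}[Calegari--Dimitrov--Tang, \cite{CDT}]\label{Thm:CDT}
Let $F\in\Z[[q]]$ be holomorphic on the upper half plane, modular of integral weight for a finite index subgroup of $\SL_2(\Z)$, and meromorphic at the cusps. Then $F$ is modular for a congruence subgroup.
\end{thm}

\begin{thm}[The $p$-adic analytic subgroup theorem, \cite{FP}]\label{Thm:AST}
Let $B$ be an abelian variety over $\overline\Q$, and let $y\in B(\overline\Q)$ generate a Zariski dense subgroup. Then $\log_\omega y\neq0$ for every non-zero invariant differential $\omega$ defined over $\overline\Q$, where $\log_\omega$ is the $p$-adic abelian logarithm.
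\end{thm}

For $L\cong\Z_p^r$ put $\widehat L=\Hom_{\Z_p}(L,\mup)$. A \emph{flat} is a subset $\{\chi\in\widehat L:\chi(e)=\zeta\}$ with $e\in L$ non-zero and $\zeta\in\mup$.

\begin{thm}[Monsky, \cite{Mo}; see also \cite{Sb}]\label{Thm:Monsky}
The zeros in $\widehat L$ of a non-zero element of $\cO[[L]]$ lie in finitely many flats.
\end{thm}

\section{Toric periods in the tower}\label{Sec:periods}

Put $I=\bigcap_{f\in\Sigma}\ker\lambda_f\subset\T$. We use the periods of imaginary quadratic tori to show that $I$ cuts out no further newform. We then use the period of the split torus to show that $I$ is large.

\subsection{Imaginary quadratic tori}
\begin{prop}\label{Prop:closed}
If $f\in\cF$ and $\lambda_f(I)=0$, then $f$ is exceptional.
\end{prop}
\begin{proof}
Let $K$ be an imaginary quadratic field in which $2$ and $p$ split. Let $C_K\subset X^{\rm ord}$ be the Galois stable set of $j$-invariants with multiplication by $\cO_K$.

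Let $\T^0_n$ be the quotient of $\T^0$ acting faithfully on the newforms of level at most $p^n$. For $\phi\in\Hom(\T_n^0,\Z_p)$ the series $\sum_{p\nmid m}\phi(T_m)q^m$ is a weight two form on $\Gamma_0(p^{n+1})$. By Section \ref{Sec:padic}, $\phi^\flat=\sum_{p\nmid m}\phi(T_m)q^m/m$ is a function on $X^{\rm ord}$ bounded by $1$. So $\phi\mapsto\sum_{x\in C_K}\phi^\flat(x)$ is a $\Z_p$-valued linear form, that is, an element of $\T_n^0$. These elements are compatible and define $\cL_K\in\T^0$ with
$$\lambda_f(\cL_K)=\sum_{x\in C_K}f^\flat(x),\qquad f^\flat=\sum_{p\nmid m}a_m(f)q^m/m.$$

Let $f$ have level $p^c$ and put $\omega_f=f\,dq/q$. Embed $X^{\rm ord}$ in $X_0(p^c)$ by the canonical subgroup. Then $y_K=\sum_{x\in C_K}(x-\infty)$ is the usual Heegner point. We claim that
\begin{equation}\label{Eq:log}
\lambda_f(\cL_K)=\Bigl(1-\frac{a_p(f)}{p}\Bigr)\log_{\omega_f}y_K.
\end{equation}
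Let $\varphi$ be the Frobenius map of $X^{\rm ord}$, given by $q\mapsto q^p$ at the cusp, and let $U$ be the trace along $\varphi$. The function $l(x)=\log_{\omega_f}(x-\infty)$ is an analytic primitive of $\omega_f$ on each residue disc (see \cite[Section 3]{KRZ}), and $Ul=a_p(f)l$. Therefore
$$l-p^{-1}a_p(f)\,l\circ\varphi-f^\flat$$
is constant on each residue disc and is killed by $U$. The preimage of a residue disc under $\varphi$ is a single residue disc, and every residue disc arises in this way. So this function is zero. As $\varphi$ permutes $C_K$, we get \eqref{Eq:log}. Note that $a_p(f)\in\{0,\pm1\}$.

If $f$ is exceptional, so are its conjugates, and the image of $y_K$ in $A_f$ is torsion by \cite{GZ}. Hence every lift of $\cL_K$ to $\T$ lies in $I$.

Suppose that $f$ is not exceptional. By \cite{BFH,FH} we can choose $K$ so that $L(f/K,s)$ has a simple zero at $s=1$. The image $y$ of $y_K$ in $A_f(K)$ then has infinite order, and complex conjugation sends it to $\pm y$ modulo torsion. So the identity component of the Zariski closure of $\Z y$ is defined over $\Q$. It is all of $A_f$, since $A_f$ is simple over $\Q$. Theorem \ref{Thm:AST} and \eqref{Eq:log} give $\lambda_f(\cL_K)\neq0$. Thus $\lambda_f(I)\neq0$.
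\end{proof}

\subsection{Forms of level one}
We need a supply of non-vanishing periods, and we take it from level one.

\begin{lem}\label{Lem:levelone}
If $g$ is a cuspidal eigenform for $\SL_2(\Z)$ of weight $k\equiv0\bmod 4$, then $L(g,k/2)\neq0$.
\end{lem}
\begin{proof}
Put $\kappa=k/2$. Let $\sum c(n)q^n$ be the corresponding form of weight $\kappa+1/2$ in Kohnen's plus space, with algebraic coefficients. For a positive fundamental discriminant $D$, or $D=1$, we have $c(D)\neq0$ if and only if $L(g\otimes\chi_D,\kappa)\neq0$ \cite{KZ}. By \cite{FH} this happens for some $D\equiv1\bmod8$. So $h=\sum_{n\equiv1\,(8)}c(n)q^n$ is a non-zero form of $2$-power level and trivial character.

Scale $h$ so that it has a non-zero reduction $\bar h=\sum b_nq^n$ at a prime above $2$. Multiplying by the seventh power of $\sum_{n\in\Z} q^{n^2}\equiv1$, we see from Section \ref{Sec:padic}(a) that $\bar h$ is a polynomial in $\Delta$. Only odd powers of $\Delta$ occur.

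By Nicolas and Serre \cite{NS}, the operators $T_r$, for odd primes $r$, act locally nilpotently on the span of these odd powers. Moreover every $T_n$ with $n$ odd is a power series in $T_3$ and $T_5$. In particular $a_r(g)$ reduces to $0$. The relation
$$c(r^2n)+\Bigl(\frac nr\Bigr)r^{\kappa-1}c(n)+r^{2\kappa-1}c(n/r^2)=a_r(g)c(n)$$
therefore reduces to $T_r^2\bar h=0$. So each $b_n$, being the first coefficient of $T_n\bar h$, is a linear combination of $b_1,b_3,b_5,b_{15}$. The last three vanish. Hence $b_1\neq0$ and $c(1)\neq0$.
\end{proof}

\subsection{The split torus}
Let $A\subset G$ be the diagonal torus and $w=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Define a continuous functional on $\Pi$ by
$$\cP(\Phi)=\Phi(\{0,\infty\})(1).$$
The space $\Pi^{AG_n}$ consists of the plus modular symbols for $\Gamma_0(p^{2n})$, and $\cP$ is their value on $\{0,\infty\}$. So $\cP$ vanishes on $\pi_f^A$ when $L(f,1)=0$.

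For even $k\geq 2$ put $V_k=\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$. The line $V_k^A$ is spanned by the middle monomial, and $w$ acts on it by $(-1)^{k/2-1}$. The $A$-fixed vectors in the $V_k$-isotypic part of $\Pi$ form the space
\begin{equation}\label{Eq:weightk}
\Hom_\Gamma(\mathcal D,V_k^*)\otimes V_k^A.
\end{equation}
Over $\Qpb$ it is the sum of one eigenline for each normalized cuspidal eigenform $g$ of level one and weight $k$, and of at most one Eisenstein line. Here $\cP$ is the middle coefficient of the period polynomial. So it is non-zero on the line of $g$ when $L(g,k/2)\neq0$.

\begin{prop}\label{Prop:count}
We have $N(n)\ll p^{n/2}$.
\end{prop}
\begin{proof}
Let $M$ be the dual of the unit ball of $\Pi[I]$. It is finitely generated over $\Z_p[[G_1]]$. We first show that it is torsion.

Suppose not. Then there is a non-zero map $M\to\Z_p[[G_1]]$, and its cokernel is torsion. Dually we get a continuous $G_1$-map $\iota:C(G_1)\to\Pi[I]$. By \eqref{Eq:Harris}, the image of $C(G_1/G_n)$ has dimension $\gg p^{3n}$ for large $n$. By \eqref{Eq:smooth} it is not contained in $\mathrm{Eis}$, so it is not killed by $J$.

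Let $W$ be the span of all vectors $e\,\iota(\phi)$. Here $e\in J$, $G'$ is a compact open subgroup of $\PGL_2(\Q_p)$, $\iota:C(G')\to\Pi[I]$ is a continuous $G'$-map, and $\phi$ is locally constant. Then $W$ is non-zero and stable under $\PGL_2(\Q_p)$, and $W\otimes\Qpb$ is a sum of representations $\pi_f$. By restriction to $G\cap G'$ and induction, the maps with $G'=G$ already span $W$.

The translates $\diag(p^i,1)\varphi_{new}$, $i\in\Z$, of the new vector of $\pi_f$ are linearly independent and fixed by $A$. Up to scalars, $w$ permutes them by a reflection of $\Z$. So $W$ contains a non-zero $A$-fixed vector with $wv=-v$. Averaging over the group generated by $A$ and $w$, we find $e\in J$ and $\iota:C(G)\to\Pi[I]$ such that $e\iota$ is non-zero on
$$C^-=\{\phi\in C(G/A):w\phi=-\phi\}.$$
Regular functions on the affine variety $\PGL_2/A$ are dense in $C(G/A)$. Hence the spaces $V_k^*\otimes V_k^A$ with $4\mid k$ span a dense subspace of $C^-$, and $e\iota(\phi)\neq0$ for some $\phi$ in one of them. This vector lies in \eqref{Eq:weightk}, and it has no Eisenstein component because $e\in J$. By Lemma \ref{Lem:levelone} there is $T\in\cH$ with $\cP(Te\iota(\phi))\neq0$.

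On the other hand, let $\phi\in C(G/A)$ be locally constant. By Proposition \ref{Prop:closed}, $Te\iota(\phi)$ lies in the sum of the $\pi_f^A$ with $f\in\Sigma$, so $\cP$ kills it. Such $\phi$ are dense in $C(G/A)$, and we have a contradiction.

So $M$ is torsion, and \eqref{Eq:Harris} gives $\sum_{f\in\Sigma}\dim\pi_f^{G_n}\ll p^{2n}$. Let $f$ have level at most $p^{2n}$. The diagonal translate $\diag(p^n,1)\varphi_{new}$, as used in \cite{HSY}, is fixed by $G_n$. In the Kirillov model it equals $1$ on $p^{-n}\Z_p^\times$. Its translates by the upper unipotent subgroup of $G$ therefore span a space of dimension at least $(p-1)p^{n-1}$. Hence $N(2n)\ll p^n$.
\end{proof}

\begin{coro}\label{Cor:degree}
The degree of $\Q(f)\Q(\mup)$ over $\Q(\mup)$ is bounded for $f\in\Sigma$.
\end{coro}
\begin{proof}
If $f\in\Sigma$ has level $p^c$, then $[\Q(f):\Q]\leq N(c)\ll p^{c/2}$. Now use Lemma \ref{Lem:Brumer}.
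\end{proof}

\section{Points with algebraic eigenvalues}\label{Sec:classical}

\begin{prop}\label{Prop:classical}
Let $\lambda$ be a point of $\T^0$. Suppose that the $a_n=\lambda(T_n)$ are algebraic integers of a number field $\E$, and that all conjugates of $a_\ell$ have absolute value at most $2\sqrt\ell$, for all $\ell$. Then $\lambda=\lambda_f$ for some $f\in\cF$.
\end{prop}

The proof fills this section. Let $\cO$ contain the values of $\lambda$, and put $F=\sum_{p\nmid n}a_nq^n$. The letters $C$ and $c$ denote positive constants depending on $\lambda$, which may change from line to line.

First note that $\rho_\lambda$ is irreducible. Otherwise $a_\ell=\psi(\ell)+\ell\psi(\ell)^{-1}$ for a continuous character $\psi$ of $\Z_p^\times$, with $\psi(x)=x^s$ near $1$. All $\psi(\ell)$ are algebraic, so $s\in\Q$ by the $p$-adic six exponentials theorem \cite[Chapter III, Section 3]{Se3}. The bound on $a_\ell$ forces $s=1/2$. Then $a_\ell=\pm2\sqrt\ell$ for infinitely many $\ell$, which is impossible in a number field.

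\subsection{Approximation by quasimodular forms}
For a fixed $b$, let $\cQ_k$ be the set of series in $\cO[[q]]$ that are $\Qpb$-linear combinations of quasimodular forms on $\Gamma_1(p^b)$ of weights at most $k$. It is a saturated submodule of $\cO[[q]]$ of rank $\ll k^3$, and $\cQ_k\cQ_{k'}\subset\cQ_{k+k'}$.

\begin{lem}\label{Lem:approx}
For suitable $b$ and $C$ we have $F\in\cQ_{Cm}+p^m\cO[[q]]$ for all $m\geq1$.
\end{lem}
\begin{proof}
Put $K_1=1+pM_2(\Z_p)$. The curve $Y(p)$ retracts onto a finite graph, so $\widetilde H^1=H^1(Y(p),C(K_1,\cO))$ is a quotient of $C(K_1,\cO)^h$ for some $h$. By Theorem \ref{Thm:Pan} and \cite[Theorem 7.1]{ST}, it contains a primitive locally analytic $\lambda$-eigenvector $v$, and $v$ lifts to an $h$-tuple of locally analytic functions.

Take Taylor polynomials of these functions on the cosets of a fixed small congruence subgroup $1+p^{b'}M_2(\Z_p)$. This shows that $v$ is congruent modulo $p^m$ to a class coming from
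$$H_m=H^1(Y(p^{b'}),\text{polynomials of degree at most $Cm$ on }M_2).$$
So if an $\cO$-linear combination of the $T_n$ kills $H_m$, then $\lambda$ sends it into $p^m\cO$. Thus $\lambda\bmod p^m$ factors through the span of the $T_n$ in $\End(H_m)$. This span is a free $\cO$-module, so $\lambda\bmod p^m$ lifts to a linear form $\lambda'$ on it.

By the Eichler--Shimura isomorphism, $\lambda'$ is a linear combination of eigensystems $T_n\mapsto n^ja_n(g)$. Here $g$ is an eigenform on $\Gamma_1(p^{2b'})$, and both $|j|$ and the weight of $g$ are at most an integer $j_0\ll m$. Put $F'=\sum_{p\nmid n}\lambda'(T_n)q^n$ and $b=2b'+2$. Then $F'\equiv F\bmod p^m$ and $\theta^{j_0}F'\in\cQ_{5j_0}$.

Finally choose $R\in\Z[X]$ of degree less than $(p-1)m$ with $R(X)X^{j_0}\equiv1\bmod(X^{p-1}-1)^m$. Then $R(\theta)\theta^{j_0}F'$ lies in $\cQ_{Cm}$ and is congruent to $F$ modulo $p^m$.
\end{proof}

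\subsection{An auxiliary polynomial}
\begin{lem}\label{Lem:algebraic}
The series $F$ is algebraic over $\Q(E_2,E_4,E_6)$.
\end{lem}
\begin{proof}
By Lemma \ref{Lem:approx} and saturation, $F=\sum_{i\geq0}p^iF_i$ with $F_i\in\cQ_{C(i+1)}$. Let $D$ be large and put $m=\lfloor D^{5/4}\rfloor$. If $\Psi\in\Z[Y,X_2,X_4,X_6]$ has degree less than $D$ in each variable, then
$$\Psi^*:=\Psi(F,E_2,E_4,E_6)\in\cQ_{C(m+D)}+p^m\cO[[q]].$$
So $\Psi^*\bmod p^m$ takes at most $p^{Cm^4}\leq p^{CD^5}$ values. There are $D^4$ monomials. By the pigeonhole principle there is $\Psi\neq0$, with coefficients at most $p^{CD}$ in absolute value, such that $\Psi^*\equiv0\bmod p^m$.

The $n$-th coefficient of $\Psi^*$ is an integer of $\E$ whose conjugates are at most $(n+2)^{CD}$ and whose norm is divisible by $p^m$. It vanishes when $\log(n+2)\leq cD^{1/4}$. As $\Psi$ has at most $4D$ irreducible factors over $\Q$, one of them, say $\Psi_D$, satisfies
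$$\ord_q\Psi_D^*\geq\exp(cD^{1/4}).$$
By Theorem \ref{Thm:Nest} it involves $Y$.

The resultant of $\Psi_D$ and $\Psi_{D+1}$ with respect to $Y$ has degree $\ll D^2$ and lies in the ideal they generate. So its value at $(E_2,E_4,E_6)$ vanishes to order at least $\exp(cD^{1/4})$. By Theorem \ref{Thm:Nest} the resultant is zero, and $\Psi_{D+1}$ is proportional to $\Psi_D$. This holds for all large $D$, so $\Psi_D^*=0$.
\end{proof}

\subsection{Modularity}
\begin{lem}\label{Lem:noE2}
The series $F$ is algebraic over $\Q(E_4,E_6)$.
\end{lem}
\begin{proof}
Let $\Omega$ be the algebraic closure of $\C(E_2,E_4,E_6)$ in the field of Puiseux series in $q=e^{2\pi iz}$. The derivation $\partial=\partial/\partial E_2$ extends uniquely to $\Omega$. It kills modular forms of all levels, as they are algebraic over $\C(E_4,E_6)$.

For rational $u>0$ and $v$, let $\alpha$ be the substitution $z\mapsto uz+v$. It permutes the modular forms of all levels, and $u\,\alpha(E_2)-E_2$ is a modular form. So $\alpha$ preserves $\Omega$, and $\partial\alpha=u^{-1}\alpha\partial$. Since $\theta\alpha=u\,\alpha\theta$, the operator $\theta\partial$ commutes with $\alpha$.

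It follows that $\theta\partial F$ satisfies the same equations as $F$, namely
\begin{equation}\label{Eq:Hecke}
F(z+1)=F(z),\qquad\sum_{j\bmod p}F\Bigl(\frac{z+j}{p}\Bigr)=0,\qquad
\frac1\ell\sum_{j\bmod \ell}F\Bigl(\frac{z+j}{\ell}\Bigr)+\ell F(\ell z)=a_\ell F(z).
\end{equation}
A Puiseux series solving \eqref{Eq:Hecke} is a Laurent series $\sum b_nq^n$ with $b_{pn}=0$ and $b_{\ell n}+\ell b_{n/\ell}=a_\ell b_n$. There is no least $n<0$ with $b_n\neq0$, as the last relation at the index $\ell n$ shows. So the series is $b_1F$. Hence $\theta\partial F=\gamma F$ for some $\gamma\in\C$.

Suppose that $\gamma\neq0$. Then $\sum a_nq^n/n$ lies in $\Omega$. Its coefficients are in $\E$, so it is algebraic over $\E(E_2,E_4,E_6)$. It is thus a simple root of a polynomial over $\cO_\E[[q]]$. Solving recursively for the coefficients, as in Eisenstein's theorem, we see that their denominators involve only finitely many primes. So for large $\ell$ the number $a_\ell/\ell$ is an algebraic integer with all conjugates less than $1$ in absolute value, and $a_\ell=0$. By Chebotarev's theorem $\rho_\lambda$ has trace zero, which is absurd.

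So $\partial F$ is constant, and it is zero by the second equation in \eqref{Eq:Hecke}. Hence the irreducible relation of Lemma \ref{Lem:algebraic} does not involve $E_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:classical}]
For each $m$, the map $\lambda\bmod p^m$ factors through some $\T_n^0$ and lifts to a linear form on it. So $F$ is a limit of weight two forms on the groups $\Gamma_0(p^n)$, and it is a $p$-adic modular form of weight $2$. By Lemma \ref{Lem:noE2} and Section \ref{Sec:padic}(c), there is a non-trivial relation $\Psi(F,E_4,E_6)=0$ over $\Q$ which is homogeneous for the weights $2,4,6$.

Every Galois conjugate $F^\sigma$ is holomorphic on the upper half plane. All $F^\sigma|_2\gamma$ with $\gamma\in\SL_2(\Z)$ satisfy the same relation. So $F^\sigma$ is modular of weight $2$ for a subgroup of finite index, and it is meromorphic at the cusps. Apply Theorem \ref{Thm:CDT} to the series $\mathrm{Tr}_{\E/\Q}(\beta F)$ for $\beta\in\cO_\E$. We find that $F$ is modular for some $\Gamma_1(N')$ with $p\mid N'$. It is holomorphic at the cusps because its coefficients grow polynomially.

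For $\ell\nmid N'$, the third equation in \eqref{Eq:Hecke} shows that $a_\ell F-T_\ell F=\ell\,(F-\langle\ell\rangle F)(\ell z)$. This is a weight two form of level prime to $\ell$ and a series in $q^\ell$, so it is zero. Hence $F$ is an eigenform. As $\rho_\lambda$ is irreducible, it is the representation attached to a cuspidal newform $f$ of weight $2$. It has cyclotomic determinant and is unramified outside $p$. So $f\in\cF$ and $\lambda=\lambda_f$.
\end{proof}

\section{Cyclotomic families}\label{Sec:families}

\subsection{Sums of roots of unity}
It is convenient to pass to subsequences by means of an ultrafilter $\cU$ on an index set. ``Almost all'' refers to $\cU$. The ultrapower $\mu^*$ of $\mup$ is a $\Z_p$-module with torsion submodule $\mup$. The latter is injective, so we can write $\mu^*=\mup\times\Lambda$. We can choose the submodule $\Lambda$ to contain any given torsion free submodule.

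Let $L\subset\Lambda$ be a finitely generated submodule. Choosing representatives for a basis of $L$ gives a character $\chi_i\in\widehat L$ for each index $i$. Another choice, or restriction from a larger $L$, gives the same $\chi_i$ for almost all $i$.

\begin{lem}\label{Lem:ultra}
\begin{enumerate}
\item If $B\in\cO[[L]]$ and $\chi_i(B)=0$ for almost all $i$, then $B=0$.
\item Let $\beta_i\in\Z[\mup]$ have all conjugates bounded independently of $i$. Then there are $L$ and an element $B$ of the group ring $\Z[\mup][L]$ with $\chi_i(B)=\beta_i$ for almost all $i$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Otherwise, by Theorem \ref{Thm:Monsky}, almost all $\chi_i$ lie in one flat $\chi(e)=\zeta$. Then $e$ is a non-zero torsion element of $\Lambda$.

(2) This is an easy case of Loxton's theorem \cite{Lo}. Representatives of $\mup/\mu_p$ form a basis of $\Z[\mup]$ over $\Z[\mu_p]$. This basis is orthogonal for the mean square of the absolute values of the conjugates. A non-zero element of $\Z[\mu_p]$ has mean square at least $1$, and only finitely many elements have bounded mean square. So $\beta_i$ is a sum of a bounded number of terms $\pm\zeta$ with $\zeta\in\mup$. For almost all $i$ the number of terms and the signs are the same. The terms then define elements of $\mu^*=\mup\times\Lambda$.
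\end{proof}

\subsection{Construction of a family}
Let $\cU$ be a non-principal ultrafilter on $\Sigma$. By Corollary \ref{Cor:degree}, almost all $f$ have the same number $d$ of conjugates over $\Q(\mup)$.

Let $\cS$ be the ring of symmetric tensors in $\cH^{\otimes d}$. For $T\in\cH$ put $P_T=\prod_{i=1}^d(X-T^{(i)})\in\cS[X]$, where $T^{(i)}$ is $T$ in the $i$-th factor. Let $R$ be the $d$-fold completed tensor power of $\T/I$ over $\Z_p$, and let $\bS$ be the closure of the image of $\cS$ in $R$.

Choose finitely many topological generators $T_\ell$ of $\T$. The coefficients of their polynomials $P_{T_\ell}$ generate a closed Noetherian subring of $\bS$, over which $R$ is finite. So $R$ is finite over $\bS$, and $\bS$ is topologically generated by finitely many elements $s_1,\dots,s_h\in\cS$.

The $d$ conjugates of $f$ define a homomorphism $x_f:\bS\to\Qpb$, which determines them. For fixed $s\in\cS$, the numbers $x_f(s)$ lie in $\Z[\mup]$ and have bounded conjugates, by the Ramanujan bound. Let $B_s$ be the element given by Lemma \ref{Lem:ultra}(2). From now on $L$ is the submodule of $\Lambda$ generated by the supports of $B_{s_1},\dots,B_{s_h}$. Choose $a\geq1$ so that $\Z[\mu_{p^a}]$ contains their coefficients, and put $\cO=\Z_p[\mu_{p^a}]$.

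\begin{lem}\label{Lem:Phi}
There is a continuous homomorphism $\Phi:\bS\to\cO[[L]]$ with $\chi_f\circ\Phi=x_f$ for almost all $f$. It maps $\cS$ into the group ring $\Z[\mu_{p^a}][L]$. Moreover $L\neq0$.
\end{lem}
\begin{proof}
Choose integers $n_j$ congruent to $B_{s_j}$ modulo the maximal ideal of $\cO[[L]]$. Almost all $x_f$ factor through the local factor of $\bS$ with maximal ideal generated by $p$ and the $s_j-n_j$. This factor is a quotient of $\Z_p[[X_1,\dots,X_h]]$, with $X_j\mapsto s_j-n_j$. Substitute $X_j=B_{s_j}-n_j$ in any relation. The result is killed by almost all $\chi_f$, so it is zero by Lemma \ref{Lem:ultra}(1). This defines $\Phi$.

Let $s\in\cS$. Choose $L'\supset L$ and $\cO'\supset\cO$ with $B_s\in\cO'[L']$. By Lemma \ref{Lem:ultra}(1), $\Phi(s)=B_s$ in $\cO'[[L']]$. So the finitely supported measure $B_s$ on $L'$ is supported on $L$ and has values in $\cO\cap\Z[\mup]=\Z[\mu_{p^a}]$.

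If $L=0$, then $x_f$ is the same for almost all $f$. This is impossible, as $\cU$ is not principal.
\end{proof}

So far $\Phi$ is known to give newforms only at the characters $\chi_f$, which may be very sparse.

\begin{prop}\label{Prop:allpoints}
For every $\chi\in\widehat L$ there are $f_{\chi,1},\dots,f_{\chi,d}\in\Sigma$ such that
\begin{equation}\label{Eq:charpoly}
\chi(\Phi(P_T))=\prod_{i=1}^d\bigl(X-\lambda_{f_{\chi,i}}(T)\bigr)\qquad\text{for all }T\in\cH.
\end{equation}
If $\chi^{p^m}=1$, these forms have level at most $p^{2m+C}$, with $C$ independent of $\chi$ and $m$.
\end{prop}
\begin{proof}
The homomorphism $\chi\circ\Phi$ extends to the finite $\bS$-algebra $R$. This gives points $\lambda_1,\dots,\lambda_d$ of $\T/I$, which is a quotient of $\T^0$, such that the $\lambda_i(T)$ are the roots of $\chi(\Phi(P_T))$. By Lemma \ref{Lem:Phi} this monic polynomial has coefficients in $\Z[\mu_{p^a},\mu_{p^m}]$. So $\lambda_i(\cH)$ consists of algebraic integers of degree at most $dp^{a+m}$. It therefore generates a number field of at most that degree.

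Next we check the Ramanujan bound. Fix $\ell$ and an embedding $\sigma_0:\Q(\mu_{p^a})\to\C$. Let $L_0\subset L$ be the abstract group generated by the supports of the coefficients of $\Phi(P_{T_\ell})$. In the compact torus $\Hom(L_0,S^1)$, consider the closed set $Z$ of characters at which all roots of $\sigma_0\Phi(P_{T_\ell})$ have absolute value at most $2\sqrt\ell$.

For almost all $f$, the set $Z$ contains $\sigma\circ\chi_f$ for every extension $\sigma$ of $\sigma_0$ to $\Q(\mup)$. For non-zero $e\in L_0$ we have $\chi_f(e)\notin\mu_{p^a}$ for almost all $f$, and then the mean of $\sigma\chi_f(e)$ over $\sigma$ is zero. So the uniform measures on these orbits converge along $\cU$ to Haar measure. Hence $Z$ is the whole torus. In particular it contains every $\sigma\circ\chi$.

Proposition \ref{Prop:classical} now shows that $\lambda_i$ comes from a form $f_{\chi,i}\in\cF$. It is exceptional by Proposition \ref{Prop:closed}. The bound on its level follows from the bound on its degree and Lemma \ref{Lem:Brumer}.
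\end{proof}

\subsection{The size of the family}
\begin{lem}\label{Lem:orbit}
For $\chi$ outside finitely many flats, $f_{\chi,1},\dots,f_{\chi,d}$ are distinct and form one Galois orbit over $\Q(\mup)$.
\end{lem}
\begin{proof}
By \eqref{Eq:charpoly} and the linear independence of eigensystems, the multiset of the $f_{\chi,i}$ is Galois stable over $\Q(\mup)$. Call $\chi$ bad if this multiset is a union of two non-empty stable multisets.

Suppose that finitely many flats do not cover the bad characters. Then there is an ultrafilter on the bad characters for which each flat is negligible. The map $e\mapsto(\chi(e))_\chi$ embeds $L$ in the corresponding ultrapower. Choose a complement $\Lambda'\supset L$ to $\mup$. Almost all bad $\chi$ give a decomposition with the same sizes $d_1,d_2>0$. Apply Lemma \ref{Lem:ultra} to the coefficients of the two corresponding factors of \eqref{Eq:charpoly}. We find that every $\Phi(P_T)$ is a product of monic polynomials of degrees $d_1$ and $d_2$ over $\Z[\mup][\Lambda']$.

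Fix one $f$ with $\chi_f\circ\Phi=x_f$, and $T\in\cH$ such that $\lambda_f(T)$ generates $\Q(f)$. Extend $\chi_f$ to a homomorphism $\Lambda'\to\mup$. We obtain a factorization over $\Q(\mup)$ of $x_f(P_T)$, which is the minimal polynomial of $\lambda_f(T)$ over that field. This is a contradiction.
\end{proof}

\begin{prop}\label{Prop:rankone}
We have $L\cong\Z_p$, and $N(n)\gg p^{n/2}$ for all large $n$.
\end{prop}
\begin{proof}
Let $r\geq1$ be the rank of $L$, and let $S$ be the union of the supports of the $B_{s_j}$. Call $\chi$ general if it satisfies the conclusion of Lemma \ref{Lem:orbit} and the $\chi(e)$, $e\in S$, are distinct modulo $\mu_{p^a}$. This excludes finitely many flats. Each flat contains $\ll p^{(r-1)m}$ characters with $\chi^{p^m}=1$. So there are $\gg p^{rm}$ general characters with $\chi^{p^m}=1$, for large $m$.

Suppose that two general characters $\chi,\chi'$ give the same orbit. Then $\chi(B_{s_j})=\chi'(B_{s_j})$ for all $j$. Elements of $\mup$ that are distinct modulo $\mu_{p^a}$ are linearly independent over $\Q(\mu_{p^a})$. Hence $\chi'(S)\subset\chi(S)\mu_{p^a}$. As $S$ generates $L$, there are boundedly many such $\chi'$ for each $\chi$.

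Distinct orbits are disjoint. So Propositions \ref{Prop:allpoints} and \ref{Prop:count} give
$$p^{rm}\ll N(2m+C)\ll p^m$$
for all large $m$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Identify $L$ with $\Z_p$ and write its elements in the group ring as $t^e$. Then $\widehat L=\mup$. Put $A_n(t)=\Phi\bigl(\sum_iT_n^{(i)}\bigr)$. By Lemma \ref{Lem:Phi} and Proposition \ref{Prop:allpoints}, these exponential polynomials specialize as in Definition \ref{Defn:family}, with all $f_{\xi,i}$ in $\Sigma$. Almost all $f$ occur among the $f_{\xi,i}$, so the $A_n$ are not all constant. Thus every non-principal ultrafilter on $\Sigma$ contains a cyclotomic family lying in $\Sigma$.

Suppose that $\Sigma$ were not a finite union of single forms and such families. Then the complements of all these sets would lie in one ultrafilter. It would be non-principal and would contain no such family, a contradiction. This proves the first assertion.

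If $\Sigma$ is infinite, it carries a non-principal ultrafilter. Then (2) holds by Propositions \ref{Prop:count} and \ref{Prop:rankone}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:main}]
The hypothesis excludes case (2), so $\Sigma$ is finite, and \cite{GZ,KoL} apply to all other forms. If there is no exceptional newform of level $p^{n+1},\dots,p^{n+k}$, then Proposition \ref{Prop:count} gives $p^{-(n+k)/2}N(n+k)\ll p^{-k/2}$. So arbitrarily long runs imply the hypothesis.
\end{proof}

\section{An example from complex multiplication}\label{Sec:example}

Cyclotomic families do exist in $\cF$. Let $p\equiv3\bmod4$, and let $K=\Q(\sqrt{-p})\subset\Q(\mu_p)$ have class number $h$. For $\alpha\in\cO_K$ prime to $p$, let $\epsilon(\alpha)$ be its quadratic residue symbol modulo $\sqrt{-p}$, and put $e(\alpha)=\log_p(\alpha/\bar\alpha)/\sqrt{-p}\in\Z_p$.

For $\xi\in\mup$, the character $(\alpha)\mapsto\epsilon(\alpha)\alpha\,\xi^{e(\alpha)}$ of the principal ideals prime to $p$ has $h$ extensions to a Hecke character. Their theta series lie in $\cF$. Summing them, we see that
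$$A_n(t)=h\sum_{(\alpha):\ \alpha\bar\alpha=n}\epsilon(\alpha)\,\alpha\,t^{e(\alpha)}$$
is a cyclotomic family of degree $h$. When $h=1$, Rohrlich's theorem \cite{Ro2} shows that only finitely many of its members are exceptional, so it is not one of the families in Theorem \ref{Thm:main}. We know of no cyclotomic family with infinitely many members without complex multiplication.

\end{document}
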